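\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title{Vector fields and automorphisms of stable varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a stable variety of dimension $n$ and volume $v$ in characteristic $p>0$. We prove that if $p>C_n\max\{1,v\}$, where $C_n$ depends only on $n$, then $X$ has neither a nontrivial global vector field nor an automorphism of order $p$. If $X$ is also irreducible, its automorphism scheme has order at most $C_nv$. Linear growth in $v$ is optimal. The singularities are arbitrary semi-log canonical ones, of any Cartier index, and the same results hold for pairs. Consequently moduli stacks of stable varieties are tame and Deligne-Mumford in this range of characteristics.
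\end{abstract}

\maketitle

\section{Introduction}

This paper determines how fast the characteristic must grow with the volume in order for the automorphism scheme of a stable variety to behave as it does in characteristic zero.

A projective variety $X$, possibly reducible, is stable if it has semi-log canonical singularities and $K_X$ is ample. Canonical models of varieties of general type are stable, and the other stable varieties are needed to compactify their moduli. The Lie algebra of $\Aut(X)$ is the space of global vector fields of $X$. It vanishes in characteristic zero, but in characteristic $p$ it can be nonzero even for smooth surfaces~\cite{La83},~\cite{SB96}. A vector field prevents the moduli stack from being Deligne-Mumford, and an automorphism of order $p$ prevents it from being tame.

For smooth curves of genus $g\geq2$ neither occurs when $p>2g+1$, and the Hurwitz bound then holds~\cite{Ro70}. For surfaces with canonical singularities, Tziolas~\cite{Tz20} asked for an inequality $p>f(K_X^2)$ which forces $\Aut(X)$ to be reduced. Boundedness shows that some $f$ exists~\cite{Tz17}, but gives no information on its growth. In~\cite{Tz20} he proved that a surface with a vector field is unirational and simply connected if $p$ exceeds a bound cubic in $K_X^2$. In~\cite{Tz20b} he excluded actions of $\mu_p$, though not of $\alpha_p$, when $\ln p>9!\,e^{7K_X^2}$.

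We show that the correct order of growth is linear, in every dimension and for all stable pairs. The coefficients of the boundary are taken in the set
\[
\Phi_N=\Big\{1-\frac{u}{Ne}\ :\ u,e\in\ZZ,\ 0\leq u\leq N,\ e\geq1\Big\},
\]
which contains $0,1/N,\ldots,1$. The main result is the following.

\begin{theorem}\label{main}
For all positive integers $n,N$ there is a constant $C=C(n,N)$ with the following property. Let $(X,\Delta)$ be a stable pair of dimension $n$, with coefficients in $\Phi_N$ and volume $v=(K_X+\Delta)^n$, over an algebraically closed field of characteristic
\[
p>C\max\{1,v\}.
\]
Then $\Aut(X,\Delta)$ is a finite reduced group scheme of order prime to $p$. If $X$ is irreducible, then $|\Aut(X,\Delta)|\leq Cv$.
\end{theorem}

This has the following consequences for the local and global moduli problems.

\begin{theorem}\label{moduli}
Let $k$ be an algebraically closed field of characteristic $p>C(n,1)\max\{1,v\}$.
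\begin{enumerate}
\item If $X$ is a stable variety over $k$ of dimension $n$ and volume $v$, then $Def(X)$ is pro-representable.
\item Let $\mathcal M$ be an algebraic stack, locally of finite type over $k$ and with finite inertia. Suppose that its geometric points are stable varieties of dimension $n$ and volume $v$, with their automorphism schemes as stabilizers. Then $\mathcal M$ is a tame Deligne-Mumford stack.
\end{enumerate}
\end{theorem}

In particular, part (2) applies to the whole moduli stack of stable surfaces~\cite{Pa17}. The main ingredient in the proof of Theorem~\ref{main} is a positivity statement whose constants depend neither on the characteristic nor on the Cartier index.

\begin{theorem}\label{positivity}
There are $p_0,a_0\in\ZZ_{>0}$ and $\varepsilon_0>0$, depending only on $n$ and $N$, with the following property. Let $(X,\Delta)$ be a normal stable pair of dimension $n$ with coefficients in $\Phi_N$, in characteristic $p>p_0$. Then the Seshadri constant of $K_X+\Delta$ at the geometric generic point is at least $\varepsilon_0$, the volume is at least $\varepsilon_0^n$, and $|\lfloor a_0(K_X+\Delta)\rfloor|$ defines a birational map.
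\end{theorem}

Some comments on these statements are in order.

Example~\ref{example} gives, for every $p\geq5$, a stable surface with a vector field and $K_X^2<p$. Products then show that for $n\geq2$ no sublinear bound is possible in Theorem~\ref{main}, even if one only asks for reducedness. On the other hand, Theorem~\ref{positivity} is proved by contradiction, so we do not obtain a numerical value of $C$.

In characteristic zero, the linear bound for the order of the automorphism group and the uniform birationality for pairs are due to Hacon, McKernan and Xu~\cite{HMX13},~\cite{HMX14}, following work of Tsuji, Takayama and Hacon-McKernan. For surfaces, lower bounds for the volume and boundedness are known in every characteristic~\cite{Al94},~\cite{HK19}. Seshadri constants of line bundles on threefolds in positive characteristic are studied in~\cite{Sa24}. Resolution of singularities in large characteristic has recently been announced~\cite{PS26}. We do not use it: resolution and the minimal model program are applied only in characteristic zero.

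The proof of Theorem~\ref{main} treats the three group schemes of order $p$ in two different ways. A quotient by $\mu_p$ is again a stable pair, of volume $v/p$, so Theorem~\ref{positivity} bounds $p$. Quotients by $\alpha_p$ and $\ZZ/p$ need not be log canonical. For these two groups, cubic invariants of $\mathbb G_a$ show that for large $p$ the action is birationally a translation of an affine line, and this is incompatible with the existence of log pluricanonical forms.

For Theorem~\ref{positivity}, we show that a small Seshadri constant produces a fibration whose fibers are birationally bounded. The difficulty peculiar to characteristic $p$ is to prove that this fibration is separable. Once this is done, the fibers can be compared with a variety in characteristic zero, although $X$ itself cannot.

The paper is organized as follows. Section~\ref{sec-forms} constructs pluricanonical forms by means of the Frobenius trace. Section~\ref{sec-actions} studies actions of group schemes of order $p$. Section~\ref{sec-method} sets up the proof of Theorem~\ref{positivity}, which occupies Sections~\ref{sec-fibration},~\ref{sec-adjunction} and~\ref{sec-zero}. Theorems~\ref{main} and~\ref{moduli} are proved in Section~\ref{sec-end}.

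\section{Notation-Terminology}

The base field $k$ is algebraically closed of characteristic $p>0$. The absolute Frobenius is denoted by $\Fr$.

Let $X$ be a normal variety and $\Delta$ an effective $\QQ$-divisor with $K_X+\Delta$ $\QQ$-Cartier. A prime divisor $E$ over $X$ is a prime divisor on a normal birational model $\pi\colon X'\to X$, identified with its valuation. Its log discrepancy $A(E)$ is the coefficient of $E$ in $K_{X'}+E-\pi^*(K_X+\Delta)$. The pair is log canonical if $A(E)\geq0$ for all $E$.

A stable pair consists of a connected, reduced, equidimensional projective scheme $X$, which is $S_2$ and at worst nodal in codimension one, and an effective $\QQ$-divisor $\Delta$ with no component in the singular locus. It is required that $K_X+\Delta$ is an ample $\QQ$-Cartier divisor and that the normalization, with boundary $\Delta$ plus the conductor, is log canonical. The group scheme $\Aut(X,\Delta)\subset\Aut(X)$ is the simultaneous stabilizer, for all $\delta>0$, of the reduced union of the components of $\Delta$ of coefficient $\delta$. Its Lie algebra consists of the vector fields tangent to every component of $\Delta$.

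For a normal stable pair of dimension $n$ we always write
\[
L=K_X+\Delta,\qquad R_a=H^0(X,\lfloor aL\rfloor).
\]
A nonzero $s\in R_a$ is a rational $a$-canonical form such that $D_s=\dv(s)+a\Delta$ is effective. If $\ord_Es$ denotes its order as a form, then
\begin{equation}\label{eq-pole}
\ord_Es=\ord_ED_s-a(1-A(E))\geq-a(1-A(E))\geq-a.
\end{equation}

The nonzero elements of $\Phi_N$ are at least $1/(2N)$, and $1$ is its only accumulation point. Moreover,
\begin{equation}\label{eq-round}
K_X+\lceil bL\rceil\leq\lfloor(b+1)L\rfloor\quad\text{if $N$ divides $b+1$.}
\end{equation}
Indeed, if $\delta=1-u/(Ne)$, then the fractional part of $(b+1)\delta$ is at most $1-1/e\leq\delta$.

The Seshadri constant $\varepsilon(L;x)$ at a smooth point $x$ is the infimum of $(L\cdot\gamma)/\mult_x\gamma$ over the curves $\gamma$ through $x$. It satisfies $\varepsilon(L;x)^n\leq L^n$. If $\varepsilon(L;x)>c$, then every sufficiently large Cartier multiple $\ell L$ separates $\lfloor c\ell\rfloor$-jets at $x$~\cite[\S5.1]{La04},~\cite{MS14}. The geometric generic point of $X$ is the tautological point with values in an algebraic closure $\KK$ of $k(X)$. It is a closed point of $X_\KK$.

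\section{Pluricanonical forms and their jets.}\label{sec-forms}

Put $q=p^e$. For a Weil divisor $D$ on a normal variety there is a trace map $\Fr^e_*\OO(K+qD)\to\OO(K+D)$. In local coordinates it sends $\prod z_j^{\beta_j-1}dz$ to $\prod z_j^{\beta_j/q-1}dz$ if $q$ divides every $\beta_j$, and to zero otherwise. Lemmas~\ref{generation} and~\ref{jets} adapt arguments of Keeler~\cite{Ke08} and Musta\c t\u a-Schwede~\cite{MS14}.

\begin{lemma}\label{generation}
Let $X'$ be a normal projective variety of dimension $n$, $\Sigma$ a reduced divisor on it, and $g\colon X'\to\PP^M$ a morphism which is generically finite onto its image. Put $H=g^*\OO(1)$. Then $g_*\OO(K_{X'}+\Sigma+(n+1)H)$ is generated by global sections at every point of codimension at most one of $g(X')$.
\end{lemma}

\begin{proof}
Let $\mathcal F=g_*\OO(K_{X'}+\Sigma)$. Over such a point $g$ is finite, and $X'$ and $\Sigma$ are smooth. Hence the trace $\Fr^e_*\mathcal F\to\mathcal F$ is surjective there. For $1\leq j\leq n$ and $e\gg0$, Serre vanishing gives
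\[
H^j((\Fr^e_*\mathcal F)(n+1-j))=H^j(\mathcal F(q(n+1-j)))=0.
\]
So $(\Fr^e_*\mathcal F)(n+1)$ is $0$-regular, and therefore globally generated.
\end{proof}

In the rest of this section $(X,\Delta)$ is a normal stable pair with coefficients in $\Phi_N$.

\begin{corollary}\label{adjoint}
Suppose that a subspace of $R_a$ defines a generically finite rational map $g$, with closed image $g(X)$. Then
\begin{enumerate}
\item $R_{(n+2)a+1}$ defines a birational map.
\item There is a nonzero $s\in R_{(n+1)a+1}$ such that $\ord_ED_s\geq1/(2N)$ if $E$ is a component of $\Delta$, and also if $E$ is exceptional over $X$ and its center on $g(X)$ is a divisor.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $X'$ be the normalized graph of $g$ and $\Sigma$ the reduced exceptional divisor of $X'\to X$. A nonzero section of $K_{X'}+\Sigma+jH$ gives an element $s\in R_{ja+1}$ with $D_s\geq\Delta$. By Lemma~\ref{generation}, the ratios of sections of $K_{X'}+(n+1)H$ span $k(X)$ over the function field of $g(X)$. Multiplying by the sections of $H$ gives (1).

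Let $s$ come from a nonzero section of $K_{X'}+(n+1)H$. An exceptional $E$ as in (2) is a component of $\Sigma$, and some section $s'$ generates $K_{X'}+\Sigma+(n+1)H$ at its generic point. Then $\ord_ED_s\geq\ord_E(s/s')\geq1$.
\end{proof}

\begin{lemma}\label{jets}
Let $x$ be a smooth closed point of $X$ outside $\Delta$, and $0\leq d<n$. Let $s_0,\ldots,s_d\in R_a$ be such that $s_0(x)\neq0$ and the functions $u_j=s_j/s_0$, $1\leq j\leq d$, vanish at $x$ with independent differentials. (No sections are required if $d=0$.) Let $S\subset X$ be the closed subvariety given near $x$ by $u_1=\cdots=u_d=0$. Suppose that $N$ divides $b+1$ and $b\,\varepsilon(L|_S;x)>M+n$. Then $R_{da+b+1}$ separates $M$-jets on $S$ at $x$.
\end{lemma}

\begin{proof}
There is a constant $c$ such that for all large $q$ one can find a Cartier multiple $\ell L$, with $\ell\geq qb-c$, for which $K_X+\lfloor qbL\rfloor-\ell L$ has a section not vanishing at $x$. For $q\gg0$ the sections of $\ell L|_S$ extend to $X$. Hence $K_X+q\lceil bL\rceil$ separates $q(M+n)$-jets on $S$ at $x$.

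Complete the $u_j$ to local coordinates by $y_1,\ldots,y_{n-d}$. Given $\alpha$ with $|\alpha|\leq M$, choose a section $\sigma$ whose jet on $S$ is $\prod y_j^{q\alpha_j+q-1}$. The trace of $\sigma\prod_{j=1}^ds_0s_j^{q-1}$ is a section of $K_X+\lceil bL\rceil+d\lfloor aL\rfloor$ whose $M$-jet on $S$ is $y^\alpha$. By (\ref{eq-round}) it lies in $R_{da+b+1}$.
\end{proof}

\begin{corollary}\label{birational}
Suppose that $\varepsilon(L;x)>1/m$ at the geometric generic point, where $m$ is a positive integer. Then $R_a$ defines a birational map for $a=(n+2)^2Nm+1$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{jets} over $\KK$ with $d=0$, $M=1$ and $b+1=(n+2)Nm$. Then apply Corollary~\ref{adjoint}.
\end{proof}

We also need the method of differentiating in the parameter, from~\cite{EKL95}. Let $U$ be a smooth affine variety with \'etale coordinates $z_1,\ldots,z_n$, and let $V\subset\OO(U)$ be a finite dimensional subspace. Denote by $V^j(x_1)$ the subspace of elements of order at least $j$ at a point $x_1$, after extending scalars to the field of that point. Over a dense open subset these spaces form a vector bundle $V^j$. Its local sections are the functions $\sigma(x_1,x_2)=\sum c_\nu(x_1)s_\nu(x_2)$, with $s_\nu\in V$, which lie in the $j$-th power of the ideal of the diagonal.

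\begin{lemma}\label{differentiate}
\begin{enumerate}
\item At the geometric generic point $x$, the graded space of leading forms $\bigoplus_jV^j(x)/V^{j+1}(x)\subset\KK[z_1,\ldots,z_n]$ is closed under partial derivatives.
\item Let $\mathcal G\subsetneq U\times U$ be an irreducible closed subvariety which contains the diagonal and whose second projection is generically smooth. If the sections of $V^j$ vanish on $\mathcal G$, then the sections of $V^{j+e}$ have order greater than $e$ along $\mathcal G$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Hasse derivative of order at most $e$ in the variable $x_1$ sends sections of $V^{j+e}$ to sections of $V^j$. For $e=1$ this gives (1), since the leading form of $\sigma$ is a form in $z(x_2)-z(x_1)$.

In (2) it shows that $\sigma(\cdot,x_2)$ has order greater than $e$ at $x_1$, for $(x_1,x_2)\in\mathcal G$ general. At such a point $U\times\{x_2\}$ is transversal to $\mathcal G$, so this order is the order of $\sigma$ along $\mathcal G$.
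\end{proof}

\section{Actions of group schemes of order $p$.}\label{sec-actions}

In this section $(X,\Delta)$ is a normal stable pair of dimension $n$ and volume $v$, with coefficients in $\Phi_N$. The first proposition is essentially known; see~\cite{Po23} for the singularities of quotients by $\mu_p$.

\begin{proposition}\label{quotient}
Let $G\subset\Aut(X,\Delta)$ be either $\mu_p$ or a finite group of order prime to $p$. Then $Y=X/G$ has a boundary $\Delta_Y$ with coefficients in $\Phi_N$ such that $(Y,\Delta_Y)$ is a normal stable pair of volume $v/|G|$.
\end{proposition}

\begin{proof}
Let $\pi\colon X\to Y$ be the quotient map. For a prime divisor $E$ over $X$, let $E_Y$ be the corresponding divisor over $Y$ and $e$ the ramification index.

Suppose that $|G|$ is prime to $p$. For $E\subset X$, give $E_Y$ the coefficient $1-A(E)/e$. By the Hurwitz formula, $L=\pi^*(K_Y+\Delta_Y)$ and $eA(E_Y)=A(E)$ for all $E$ over $X$.

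Suppose that $G=\mu_p$ corresponds to a vector field $D$ with $D^p=D$. Let $t$ be a uniformizer of $E$ and $c$ the order of $D$ along $E$. If $t^{-c}D$ is tangent to $E$, then $e=1$, and we put $o=c$. Otherwise $e=p$, and we put $o=c-1$. The formula $K_{X'}=\pi^*K_{Y'}+(p-1)\dv(D)$ of~\cite{RS76} holds in codimension one, compatibly on all normal models $Y'$ of $Y$ and their normalizations $X'$ in $k(X)$. At the generic point of $E$ it reads
\begin{equation}\label{eq-RS}
K_{X'}+E=\pi^*(K_{Y'}+E_Y)+(p-1)oE.
\end{equation}
The derivation $D$ increases $\ord_E$ by at least $o$. Since $D^p=D\neq0$, it follows that $o\leq0$.

Let $E\subset X$, so that $c\geq0$. If $o=0$, give $E_Y$ the coefficient $1-A(E)/e$. Otherwise $o=-1$, $e=p$ and $E$ is not a component of $\Delta$; give $E_Y$ the coefficient zero. Only finitely many coefficients are nonzero. By (\ref{eq-RS}), $L=\pi^*(K_Y+\Delta_Y)$ and $eA(E_Y)=A(E)-(p-1)o\geq0$ for all $E$ over $X$.

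In both cases the coefficients lie in $\Phi_N$. The divisor $K_Y+\Delta_Y$ is $\QQ$-Cartier and ample because its pullback is, and the formula for the volume follows.
\end{proof}

\begin{proposition}\label{unipotent}
Suppose that $R_a$ defines a birational map and that $\Aut(X,\Delta)$ contains $G=\alpha_p$ or $G=\ZZ/p$. Put $a'=(n+1)a+1$. Then
\[
p\leq3^na'\big((aa')^nv+n\big).
\]
\end{proposition}

\begin{proof}
Suppose the contrary. The space $V=R_{aa'}$ maps $X$ birationally onto a nondegenerate variety of degree at most $\delta=(aa')^nv$. Hence $\dim V\leq\delta+n<p$. Let $\nu$ be the operator on $V$ given by the vector field if $G=\alpha_p$, and by the logarithm of a generator if $G=\ZZ/p$. It is nilpotent and nonzero, and $G$ acts on $V$ as a subgroup scheme of the group $\mathbb G_a=\{\exp(t\nu)\}$.

Choose a Jordan basis $w_{h,j}$, $j\geq0$, with $\nu w_{h,0}=0$ and $\nu w_{h,j}=w_{h,j-1}$, whose first block has size at least two. Put $\tau=w_{1,1}/w_{1,0}$. Then $\mathbb G_a$ acts by $\tau\mapsto\tau+t$.

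\textbf{Claim:} $k(X)=K_0(\tau)$, where $K_0\subset k(X)^G$ and $\tau$ is transcendental over $K_0$. For every $w\in V$, the ratio $w/w_{1,0}$ is a polynomial in $\tau$ of degree less than $\dim V$.

We use the classical quadratic and cubic seminvariants of binary forms. In $\operatorname{Sym}V$ put
\[
Q_{h,j}=\sum_{i=0}^j(-1)^iw_{h,i}w_{h,j-i},\qquad Q'_{h,j}=\sum_{i=0}^j(-1)^i(j-i)w_{h,i}w_{h,j-i}.
\]
Then $\nu Q_{h,j}=0$ and $\nu Q'_{h,j}=Q_{h,j-1}$. Therefore $\nu$ kills the cubics
\[
I_{h,j}=\begin{cases}
w_{1,0}^2w_{h,0}&\text{if $j=0$},\\
w_{1,0}Q_{h,j}&\text{if $j>0$ is even},\\
w_{1,0}Q'_{h,j}-w_{1,1}Q_{h,j-1}&\text{if $j$ is odd}.
\end{cases}
\]
These are $\mathbb G_a$-invariant, since invariance is an identity which holds over $\QQ$ and has denominators prime to $p$. For $j>0$ and $(h,j)\neq(1,1)$, the cubic $I_{h,j}$ is a nonzero constant multiple of $w_{1,0}w_{h,0}w_{h,j}$ plus a polynomial in $w_{1,0}$, $w_{1,1}$ and the $w_{h,i}$ with $i<j$.

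It follows that the coordinate ring of the open set $\prod_hw_{h,0}\neq0$ of $\operatorname{Proj}\operatorname{Sym}V$ is $\OO_0[\tau]$, where $\OO_0$ is generated by the invariants $I_{h,j}/w_{1,0}^3$ and $w_{1,0}/w_{h,0}$. The degree of $w/w_{1,0}$ in $\tau$ equals the degree of $\exp(t\nu)w$ in $t$.

Let $K_0\subset k(X)^G$ be the field generated by the image of $\OO_0$. If $\tau$ were algebraic over $K_0$, the cubics $I_{h,j}$ would define a generically finite map of degree $[k(X):K_0]\geq p$. By B\'ezout's theorem this degree is at most $3^n\delta<p$. This proves the claim.

As $G$ is unipotent, it fixes some nonzero $s_0\in R_a$. Choose $s_1,\ldots,s_n\in R_a$ such that the functions $f_j=s_j/s_0$ satisfy $\omega=df_1\wedge\cdots\wedge df_n\neq0$. Then $s_0^{n+1}\omega\in R_{a'}$. Consequently
\[
\frac{s_0}{\omega^a}=\frac{s_0^{a'}}{(s_0^{n+1}\omega)^a}\qquad\text{and}\qquad f_j=\frac{s_js_0^{a'-1}}{s_0^{a'}}
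\]
are ratios of elements of $V$.

Let $\beta$ be a nonzero $(n-1)$-form of $K_0/k$. Since the $f_j$ have a common denominator, the claim shows that $\omega/(d\tau\wedge\beta)$ is a rational function of $\tau$ of degree at most $(n+1)\dim V$. Hence $s_0=h\,(d\tau\wedge\beta)^a$, where $h$ has degree at most $a'\dim V<p$. But $h$ is $G$-invariant, so it lies in $K_0(\tau^p)$ or $K_0(\tau^p-\tau)$. Therefore $h\in K_0$. Then $s_0$ has a pole of order $2a$ along $\tau=\infty$, contrary to (\ref{eq-pole}).
\end{proof}

\begin{example}\label{example}
Let $p\geq5$, and let $\pi\colon X\to\PP^2$ be the normalization of $\PP^2$ in the field extension
\[
z^p=xy(1-x-y).
\]
Let $B$ be the union of the four lines $x=0$, $y=0$, $x+y=1$ and the line at infinity. The right hand side has order prime to $p$ along each of them, so $X$ is formally toric over $B$. Outside $B$ it has a single critical point $(1/3,1/3)$, which is nondegenerate and gives an $A_{p-1}$ singularity. Thus $X$ is log canonical.

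The derivation $z\,\partial/\partial z$ over $k(x,y)$ is regular in codimension one, and hence defines an action of $\mu_p$ on $X$. By the proof of Proposition~\ref{quotient},
\[
K_X=\pi^*\big(K_{\PP^2}+(1-1/p)B\big),\qquad K_X^2=(p-4)^2/p.
\]
The product of $X$ with $n-2$ curves of genus two is a stable $n$-fold with a vector field and volume at most $n!\,2^np$. Similarly, the curve $y^2=x^p-x$ gives smooth examples with an automorphism of order $p$.
\end{example}

\section{Methodology of the proof of Theorem~\ref{positivity}.}\label{sec-method}

By Corollary~\ref{birational} it suffices to bound the Seshadri constant. Suppose that this is impossible. Then there is a sequence of normal stable pairs $(X_i,\Delta_i)$, with $n$ and $N$ fixed, in characteristics $p_i\to\infty$, such that $\varepsilon(L_i;x_i)\to0$ at the geometric generic points $x_i$.

Choose a nonprincipal ultrafilter on the set of indices. The words \emph{almost all} refer to it, and \emph{fixed} means independent of $i$. A quantity is \emph{bounded} if it is at most a fixed number for almost all $i$. The index is omitted from now on, and every assertion is made for almost all $i$.

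Choose an integer $m$ with $1<m\,\varepsilon(L;x)\leq2$, and put
\[
P=mL,\qquad a=(n+2)^2Nm+1.
\]
Then $m\to\infty$, the ratio $a/m$ is bounded, and $R_a$ defines a birational map. The contradiction is obtained in three steps.
\begin{enumerate}
\item $X$ is birationally fibered by varieties $F$ of bounded $P$-degree, and $P$ is very positive in the directions normal to $F$.
\item The normalization of $F$ has an effective divisor $\Xi$ such that $K+\Xi$ is a small multiple of $P$.
\item The varieties $F$ give a log smooth pair in characteristic zero whose log canonical divisor has numerical dimension at most zero. This is impossible because its reductions are of log general type.
\end{enumerate}

We pass to characteristic zero in the usual way. If $\kappa_i$ are fields of characteristic $p_i$, their ultraproduct $\kappa^*$ has characteristic zero. A finite collection of varieties, maps and divisors over $\kappa^*$ is defined over a finitely generated subring, which maps to $\kappa_i$ for almost all $i$. Any given nonzero element of this subring has nonzero image for almost all $i$. Thus the collection has reductions over the $\kappa_i$, which we denote by the same letters. Smoothness, geometric integrality, intersection numbers, spaces of sections and their fixed parts are preserved for almost all $i$. So is the irreducibility of a smooth projective scheme, by \L o\'s's theorem applied to its ring of global functions.

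Conversely, geometrically reduced equidimensional subschemes of bounded degree in a fixed projective space have finitely many Hilbert polynomials~\cite[\S2]{Gr61}. They are therefore defined by equations of bounded degree, and a sequence of them comes from $\kappa^*$.

The notation of this section remains in force until the end of Section~\ref{sec-zero}.

\section{The fibration defined by a small Seshadri constant.}\label{sec-fibration}

In characteristic zero, gaps in the base loci below are studied in~\cite{EKL95} and~\cite{AI20}. Here the inequality $K_X\leq L$ is used, through Lemma~\ref{jets}, to rule out inseparability.

\begin{proposition}\label{fibration}
There are a fixed $d\geq1$, a smooth $k$-variety $T$ of dimension $r=n-d$, and a closed subvariety $\mathcal U\subset T\times X$, flat over $T$ with pairwise distinct geometrically integral fibers $F_t$, such that $\mathcal U\to X$ is birational. If $y\in T(\KK)$ is the image of $x$ and $F=F_y$, then
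\begin{enumerate}
\item $P^d\cdot F$ is bounded.
\item For every fixed integer $\lambda>0$ there is a Cartier multiple $\ell P$ such that $F$ is an irreducible component of the base locus of the sections of $\ell P$ of order at least $\lambda\ell$ along $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Bs(\lambda)\subset X_\KK$ be the intersection of the supports of the divisors $D_s$, for all $c\geq1$ and all nonzero $s\in R_c\otimes\KK$ with $\ord_xs\geq\lambda c/m$. These sets increase with $\lambda$. A curve $\gamma$ through $x$ which is not contained in $\Bs(\lambda)$ satisfies
\begin{equation}\label{eq-curve}
P\cdot\gamma\geq\lambda\mult_x\gamma.
\end{equation}
Hence $\dim_x\Bs(3)\geq1$. So there are fixed integers $d\geq1$ and $\lambda_0$ such that $\dim_x\Bs(\lambda)=d$ for every fixed $\lambda\geq\lambda_0$. Let $F$ be a $d$-dimensional component of $\Bs(\lambda_0)$ through $x$.

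If $d=n$, then no nonzero section of $\ell P$ has order at least $\lambda_0\ell$ at $x$. Thus $P^n\leq\lambda_0^n$, and we take $T$ to be a point. Suppose from now on that $r=n-d>0$. Put $b=2Nm-1$, $c=da+b+1$ and $V=R_c$. Let $c_0$ be a fixed integer with $c\leq c_0m$. We regard $V$ as a space of functions on a small open set $U\subset X$, as in Lemma~\ref{differentiate}.

\textbf{Claim 1:} For every fixed $j$ there are $\sigma_1,\ldots,\sigma_r\in V^j(x)$ whose leading forms are the $j$-th powers of independent linear forms $l_1,\ldots,l_r$.

Fix $M$ and $\lambda>\max\{\lambda_0,M+n\}$. Since $R_a$ embeds a neighborhood of $x$, $d$ general members through $x$ cut out a subvariety $S$ which is smooth at $x$ and such that $x$ is isolated in $S\cap\Bs(\lambda)$. By (\ref{eq-curve}), $\varepsilon(P|_S;x)\geq\lambda$. By Lemma~\ref{jets}, $V$ separates $M$-jets on $S$. So the spaces $G_j=V^j(x)/V^{j+1}(x)$ satisfy
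\begin{equation}\label{eq-growth}
\sum_{j\leq M}\dim G_j\geq\binom{M+r}{r}.
\end{equation}

Let $G^*_j\subset\KK^*[z]_j$ be their ultraproducts, and let $J_j\subset\KK^*[\partial_1,\ldots,\partial_n]_j$ be the annihilator of $G_j^*$. Since the ultraproduct $\KK^*$ has characteristic zero, $G_j^*$ is also the annihilator of $J_j$. By Lemma~\ref{differentiate}, $J=\bigoplus J_j$ is an ideal. By (\ref{eq-growth}) its zero set is a cone of dimension at least $r$, and hence contains $r$ independent vectors. If $\xi$ is such a vector and $Q\in J_j$, then $Q(\partial)(\xi\cdot z)^j=j!\,Q(\xi)=0$. Therefore $(\xi\cdot z)^j\in G_j^*$. This proves Claim 1.

Let $\mathcal G\subset U\times U$ be the closure, over $k$, of the image of $\{x\}\times(F\cap U_\KK)$. It is irreducible, contains the diagonal, and has dimension at least $n+d$. Put $j_0=c_0\lambda_0$ and $j=2j_0$. The sections of $V^{j_0}$ vanish on $\mathcal G$, because $F\subset\Bs(\lambda_0)$. Shrink $U$ so that $V^{j_0}$ and $V^j$ are vector bundles on it.

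\textbf{Claim 2:} $\mathcal G$ has dimension $n+d$ and is a component of the common zero set of the sections of $V^j$. Both projections $\mathcal G\to U$ are generically smooth.

Extend the elements $\sigma_h$ of Claim 1 to local sections of $V^j$ over $\KK$, and let $\mathcal Y\supset\mathcal G_\KK$ be their zero scheme near $(x,x)$. Complete $l_1,\ldots,l_r$ to a basis of linear forms in $z$ by $w=(w_1,\ldots,w_d)$. Consider the two maps $\mathcal Y\to U_\KK\times\mathbb A^d$ given by
\[
(x_1,x_2)\mapsto(x_1,w(x_2)),\qquad(x_1,x_2)\mapsto(x_2,w(x_1)).
\]
For each of them, the fiber through $(x,x)$ is defined by $r$ equations in $r$ variables with leading forms $l_h^j$. Thus $(x,x)$ is an isolated point of the fiber, of length $j^r<p$. By semicontinuity, the fibers through all nearby points are finite of local length less than $p$. Hence $\dim\mathcal Y\leq n+d$, and both maps are generically \'etale on $\mathcal G_\KK$. This proves Claim 2.

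We now construct the fibration. Let $(x_1,x_2)\in\mathcal G$ be general, and write $\mathcal G_{x_1}$ for the fiber of the first projection. By Lemma~\ref{differentiate}, $V^j(x_1)\subset V^{j_0}(x_2)$. Hence $\mathcal G_{x_2}$ is contained in the zero set of $V^j(x_1)$. By Claim 2, near $x_2$ this zero set is $\mathcal G_{x_1}$, which is smooth of dimension $d$ there. Since $\mathcal G_{x_2}$ contains $x_2$ and has pure dimension $d$, the two fibers coincide near $x_2$.

In particular, only one component of $\mathcal G_{x_2}$ contains $x_2$. The geometric components of the generic fiber are Galois conjugate, and the diagonal gives a rational point of it. Therefore the generic fiber is geometrically irreducible. By Claim 2 it is geometrically integral. Moreover $\mathcal G_{x_1}=\mathcal G_{x_2}$.

Let $f$ be the rational map from $X$ to its Hilbert scheme which sends $x_1$ to the closure of $\mathcal G_{x_1}$. Let $T$ be a small dense open subset of its image and $\mathcal U$ the universal family. As $f$ is constant on a general $\mathcal G_{x_1}$, the rational section $x_1\mapsto(f(x_1),x_1)$ of $\mathcal U\to X$ is dominant. Thus $\mathcal U\to X$ is birational, and $F_y=F$.

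By Claim 2, Lemma~\ref{differentiate} can be applied to $\mathcal G$ and any $R_{c'}$. It gives
\begin{equation}\label{eq-mult}
\ord_xs\leq\ord_Fs+\lambda_0c'/m\qquad\text{for all nonzero }s\in R_{c'}\otimes\KK.
\end{equation}
For fixed $\lambda$, $F$ is a component of $\Bs(\lambda+\lambda_0)$. This set is cut out by the sections of a single Cartier multiple $\ell P$ which have order at least $(\lambda+\lambda_0)\ell$ at $x$. So (2) follows from (\ref{eq-mult}).

It remains to prove (1). Near $x$ the elements $\sigma_1,\ldots,\sigma_r\in V^j(x)$ define a complete intersection of multiplicity $j^r$, of which $F$ is a component. In the local ring $(\OO,\mm)$ of $X_\KK$ at the generic point of $F$, they are therefore a regular sequence generating an ideal $I\supset\mm^{j^r}$.

Choose $\sigma_0\in V$ with $\sigma_0(x)\neq0$. For $\ell$ large and divisible, choose $g_\beta\in R_{\ell m}\otimes\KK$ which restrict to a basis of $H^0(F,\ell P)$. The products
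\[
g_\beta\,\sigma_0^{\ell-|\alpha|}\sigma_1^{\alpha_1}\cdots\sigma_r^{\alpha_r}\in R_{\ell(m+c)}\otimes\KK,\qquad|\alpha|<\ell,
\]
are linearly independent modulo $I^\ell$, because $\operatorname{gr}_I\OO$ is a polynomial ring over $\OO/I$. By (\ref{eq-mult}), every nontrivial linear combination of them has order less than $(j^r+\lambda_0+\lambda_0c_0)\ell$ at $x$. Hence
\[
\frac{\ell^r}{r!}\,h^0(F,\ell P)\leq(j^r+\lambda_0+\lambda_0c_0)^n\ell^n.
\]
Letting $\ell\to\infty$ gives (1).
\end{proof}

\section{Adjunction on the fibers.}\label{sec-adjunction}

Put $\kappa=k(T)\subset k(X)$, and let $F^\nu$ be the normalization of $F$. Its function field is the fraction field of $k(X)\otimes_\kappa\KK$. Let $E$ be a prime divisor over $X$ whose valuation is trivial on $\kappa$. A prime divisor $\bar E\subset F^\nu$ \emph{lies over} $E$ if its valuation restricts to a positive multiple of $\ord_E$.

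The next proposition uses the $F$-adjunction of Schwede~\cite{Sc09} in place of Kawamata's subadjunction. Its second part will show that the coefficient of $\Xi$ is close to $1$ where different fibers meet.

\begin{proposition}\label{adjunction}
Fix an integer $\lambda>0$. There is an effective $\QQ$-divisor $\Xi$ on $F^\nu$ with
\[
K_{F^\nu}+\Xi\sim_\QQ\tau P|_{F^\nu},\qquad\tau\leq1/m+2n/\lambda,
\]
whose coefficient $\xi$ along a prime divisor $\bar E$ lying over $E$ has the following properties.
\begin{enumerate}
\item If $E$ is a divisor on $X$, then $\xi$ is at least the coefficient of $E$ in $\Delta$.
\item If $E$ is exceptional over $X$, then for a general closed point $z\in\bar E$ there is an effective $D\sim_\QQ\tau'P|_{F^\nu}$ with $\tau'\leq2n/\lambda$ and $\mult_zD\geq1-\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $r=0$, take $\Xi=\Delta$. Suppose that $r>0$, and work over $\KK$. Take $\ell$ as in Proposition~\ref{fibration}(2), and let $\mathcal A_t\subset H^0(\ell P)$ be the space of sections of order at least $\lambda\ell$ along $F_t$. In the $r$-dimensional regular local ring $(\OO,\mm)$ at the generic point of $F$, the space $\mathcal A_y$ generates an $\mm$-primary ideal $\mathfrak a\subset\mm^{\lambda\ell}$. In what follows $X$ is kept fixed and $q=p^e$ is large.

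Let $\mu$ be the largest integer with $\mathfrak a^\mu\not\subset\mm^{[q]}$. Since $\mm^{r(q-1)+1}\subset\mm^{[q]}$, we have $\mu\ell\leq r(q-1)/\lambda$. Choose a product $s_1\notin\mm^{[q]}$ of $\mu$ elements of $\mathcal A_y$. Choose, independently of $q$, generators of $\mm$ which are sections of a Cartier multiple of $L$. Let $s_2$ be a monomial of maximal degree in them such that $s_1s_2\notin\mm^{[q]}$. As $\mathfrak a$ is $\mm$-primary, this degree has a bound independent of $q$. Finally choose $s_3\in R_\rho$, not vanishing on $F$, where $(q-1+\rho)L$ is Cartier and $\rho$ has a bound independent of $q$. Then
\[
s=s_1s_2s_3\in H^0\big(M-(q-1)K_X-\lceil(q-1)\Delta\rceil\big),
\]
where $M=(q-1)\tau P$ is Cartier and $\tau\leq1/m+r/\lambda+O(1/q)$.

By duality for Frobenius, $s$ is a map $\phi\colon\Fr^e_*\OO_X(-M)\to\OO_X$. We say that $\phi$ preserves an ideal $I$ if it maps $\Fr^e_*(I(-M))$ into $I$. By construction $s\in(\mm^{[q]}:\mm)$ and $s\notin\mm^{[q]}$. By Fedder's lemma~\cite{Fe83}, $\phi$ preserves $I_F$ and induces a nonzero map $\phi_F$ on $F$.

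The map $\phi_F$ extends to $F^\nu$ and preserves the conductor $\mathfrak c$. To see this, trivialize $M$ locally and let $g\in\OO_{F^\nu}$, $h\in\mathfrak c$. Then $g\phi_F(h)=\phi_F(g^qh)\in\OO_F$, so $\phi_F(h)\in\mathfrak c$. Next $h\phi_F(g)=\phi_F(h^qg)\in\mathfrak c$, so $\phi_F(g)$ is integral over $\OO_F$.

The extended map is a nonzero section of $M-(q-1)K_{F^\nu}$. Define $(q-1)\Xi$ to be its divisor.

\textbf{Case 1: $E$ is a divisor on $X$.} Let $\delta$ be its coefficient in $\Delta$. At the image of the generic point of $\bar E$, $X$ is smooth and $E$ has an equation $h$. There $\phi(\,\cdot\,)=\phi'(h^{\lceil(q-1)\delta\rceil}\,\cdot\,)$ for a map $\phi'$ which also preserves $I_F$. Hence $\xi\geq\delta$.

\textbf{Case 2: $E$ is exceptional over $X$.} Shrink $T$ so that the spaces $\mathcal A_t$ form a vector bundle and every $F_t$ meets the smooth locus of $X$. The pairs $(t_1,t_2)$ such that all elements of $\mathcal A_{t_2}$ vanish on $F_{t_1}$ form a closed subset $\mathcal B\subset T\times T$, defined over $k$. Since $F$ is a component of the base locus of $\mathcal A_y$, the point $(y,y)$ is isolated in $\mathcal B\cap(T\times\{y\})$. So a component of $\mathcal B$ through $(y,y)$ has dimension at most $r$. It contains the diagonal, as $y$ is generic, and hence equals it. Therefore, for every $y'\neq y$ in a neighborhood of $y$, some $s'\in\mathcal A_{y'}$ does not vanish on $F$.

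Let $z\in\bar E$ be general and $z_0\in F$ its image. We show that such a $y'$ can be chosen with $z_0\in F_{y'}$. Take a projective birational morphism $\mathcal U'\to\mathcal U$, with $\mathcal U'$ normal, on which $E$ is a divisor. The point $z$ gives a point $z'\in E\cap\mathcal U'_y$. The birational morphism $\mathcal U'_y\to F$ is finite over $z_0$, since $z_0$ is a general point of a divisor of $F$. As $E$ is exceptional, there is a curve in $E$ through $z'$ which is contracted to $z_0\in X$. This curve cannot lie in $\mathcal U'_y$. Take $y'$ to be a general point of its image in $T$.

Put $\mu'=\lceil r(q-1)/(\lambda\ell)\rceil$. The section $s'^{\mu'}$ has order at least $r(q-1)$ along $F_{y'}$. By Fedder's lemma the map $\phi(s'^{\mu'}\,\cdot\,)$ preserves both $I_F$ and $I_{F_{y'}}$. Let $\psi$ be the map which it induces on $F^\nu$. Then $\psi$ preserves a nonzero proper ideal of the regular local ring $\OO_{F^\nu,z}$. This ideal is the image of $I_{F_{y'}}$ if $F$ is normal at $z_0$, and the conductor otherwise.

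Let $g$ be an element of least order $o\geq1$ in this ideal, and $h$ an equation of the divisor of $\psi$. Since $\psi(g\OO_{F^\nu,z})\subset\mm_z^o$, we have $hg\in(\mm_z^o)^{[q]}$. Thus $\ord_zh\geq(q-1)o\geq q-1$. The divisor of $\psi$ is $(q-1)\Xi+\mu'\dv(s')$, and $\mult_z\Xi=\xi$. So for large $q$ the divisor $D=\frac{\mu'}{q-1}\dv(s')$ satisfies (2).
\end{proof}

\section{The limit of the fibers in characteristic zero.}\label{sec-zero}

This section completes the proof of Theorem~\ref{positivity}. The reduction to toroidal divisors and the limiting boundary are modeled on~\cite{HMX13}. For a pseudoeffective divisor $D$, write $D=P_\sigma(D)+N_\sigma(D)$ for Nakayama's divisorial Zariski decomposition. The following is what we need from the minimal model program.

\begin{theorem}\label{char-zero}
Let $W$ be a smooth projective variety of dimension $d$ over an algebraically closed field of characteristic zero. Let $\Gamma$ be a $\QQ$-divisor with simple normal crossing support and coefficients in $[0,1]$. Suppose that either $K_W+\Gamma$ is not pseudoeffective or $P_\sigma(K_W+\Gamma)\equiv0$. Then there are a birational morphism $\mu\colon W''\to W$, with $W''$ smooth and projective, and big base point free divisors $Q_1,\ldots,Q_{d-1}$ on $W''$ such that
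\[
\mu^*(K_W+\Gamma)\cdot Q_1\cdots Q_{d-1}\leq0.
\]
\end{theorem}

\begin{proof}
The first case is~\cite[Theorem 2.2]{BDPP13}. In the second case $K_W+\Gamma$ has numerical dimension zero~\cite[V.1.12]{Na04}. By~\cite{Go11}, a $\QQ$-factorial projective dlt pair of numerical dimension zero has a log minimal model. Its log canonical divisor is numerically trivial. On a common resolution, $\mu^*(K_W+\Gamma)$ is then numerically equivalent to a divisor which is exceptional over this model. Take for every $Q_j$ the pullback of a very ample divisor on the model.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{positivity}}]
Choose $s_0,\ldots,s_{n+1}\in R_a$, with $s_0\neq0$, which define a map $g\colon X\dashrightarrow\PP^{n+1}$ birational onto its image. Let $Z_0\subset\PP^{n+1}_\kappa$ be the closure of the image of the generic fiber of $\mathcal U\to T$. It is geometrically integral with function field $k(X)$, and over $\KK$ it is birational to $F$. Let $H$ denote the hyperplane section $s_0=0$ and its pullbacks. On a common model, $H\leq D_{s_0}\sim_\QQ(a/m)P$. By Proposition~\ref{fibration}(1), $Z_0$ has bounded degree, and so it comes from $\kappa^*$.

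Let $W\to Z_0$ be a normal projective birational model and $Q$ a nef divisor on it such that $cH-Q$ is linearly equivalent to an effective divisor. For an effective $D\sim_\QQ\tau P$ on $F^\nu$, let $D_W$ be obtained by pulling $D$ back to a common model and pushing it down to $W_\KK$. Since $P$, $H$ and $Q$ are nef,
\begin{equation}\label{eq-degree}
D_W\cdot Q^{d-1}\leq\tau\,(ca/m)^{d-1}\,(P^d\cdot F).
\end{equation}
If $c$ is fixed, the right hand side is at most a fixed multiple of $\tau$.

\textbf{Step 1: A log smooth model.} Let $t_1,\ldots,t_r$ be a separating transcendence basis of $\kappa/k$. Differentiating the coefficients of the equations of $Z_0$ with respect to the $t_j$ gives a matrix which presents the sheaf of relative differentials of $Z_0\to\PP^{n+1}_k$. This sheaf vanishes at the generic point, since $g$ is birational. Hence some $r\times r$ minor is nonzero on $Z_0$, and it has bounded degree. Let $Z^\circ$ be the smooth part of the locus where it does not vanish. Then $Z^\circ$ comes from $\kappa^*$.

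The residue field of a prime divisor of $Z^\circ$ has transcendence degree $n-1$ over $k$, and is finite over the residue field of its image in $\PP^{n+1}_k$. Thus its center on $g(X)$ is a divisor. Consider the prime divisors of $Z^\circ$ which are exceptional over $X$ or are components of $\Delta$. By Corollary~\ref{adjoint}(2) and (\ref{eq-degree}) with $Q=H$, their union has bounded degree. This degree is less than $p$, so the union is geometrically reduced and comes from $\kappa^*$. Remove it from $Z^\circ$.

By Hironaka's theorem over $\kappa^*$, there is a smooth projective model $Z\to Z_0$, an isomorphism over $Z^\circ$, such that $B=Z\setminus Z^\circ$ is a simple normal crossing divisor. Every prime divisor of $Z$ over $\kappa$ which is not in $B$ is a divisor on $X$, and is not a component of $\Delta$.

\textbf{Step 2: The limiting boundary.} The log discrepancies $A_{Z,B}(E)$ are nonnegative integers. They vanish exactly for the toroidal divisors. These are the monomial valuations given by an irreducible stratum of $B$ and a primitive vector $w(E)$ of positive integral weights. This description is the same over $\kappa^*$ and over almost all $\kappa_i$. The toroidal divisors over $Z_\KK$ are the components of their base changes.

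For $E$ toroidal, put $\theta_i(E)=1$ if $E$ is exceptional over $X_i$. Otherwise let $\theta_i(E)$ be its coefficient in $\Delta_i$. Let $\theta(E)$ be the limit along the ultrafilter. Since $1$ is the only accumulation point of $\Phi_N$, we have $\theta(E)\in\Phi_N$ and $\theta_i(E)\leq\theta(E)$ for almost all $i$.

For a given stratum, the vectors $w(E)/(1-\theta(E))$ with $\theta(E)<1$ have entries in $\frac1{N!}\ZZ_{>0}$. By Dickson's lemma there are finitely many of them such that each of the others is, entry by entry, at least one of these. Blowing up strata, choose over $\kappa^*$ a model $W\to Z$ which contains divisors giving these finitely many vectors, for every stratum. Put $\Gamma=\sum\theta(E)E$, where the sum is over the toroidal divisors on $W$.

By log canonicity, $1-A(E)\leq\theta_i(E)\leq\theta(E)$ for these divisors. All the other prime divisors of $W$ over $\kappa$ have $A(E)=1$. Now $W$ is the generic fiber of a smooth family over an open subset of $T$. By (\ref{eq-pole}), division by $(dt_1\wedge\cdots\wedge dt_r)^a$ therefore embeds $R_a$ in $H^0(W,\lfloor a(K_W+\Gamma)\rfloor)$. Hence
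\begin{equation}\label{eq-big}
K_W+\Gamma\text{ is big over $\kappa_i$ for almost all $i$.}
\end{equation}

\textbf{Step 3: Moving parts.} Fix a very ample divisor $Q$ on $W$ over $\kappa^*$.

\textbf{Claim:} There is a fixed $C_1$ with the following property. For every rational $t>0$ and every sufficiently divisible $\ell$, the moving part of $|\ell(K_W+\Gamma+tH)|$ over $\kappa^*$ has $Q$-degree at most $C_1\ell t$.

Choose over $\kappa^*$, independently of $t$, a rational function $h$ and an integer $c_1>0$ with $\dv(h)+c_1H\geq B$ on $Z$. Now fix $t$ and $\ell$. Let $\omega$ be a nonzero section of $\ell(K_W+\Gamma+tH)$, viewed as a rational pluricanonical form. The divisor $D=\dv(\omega)+\ell B+\ell tH$ on $Z$ is effective, and for every $E$ over $Z$,
\begin{equation}\label{eq-order}
\ord_E\omega+\ell t\ord_EH=\ord_ED+\ell(A_{Z,B}(E)-1).
\end{equation}
For the toroidal divisors on $W$ this gives
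\begin{equation}\label{eq-toroidal}
\ord_ED\geq\ell(1-\theta(E)).
\end{equation}
The value of a monomial valuation on an effective divisor is homogeneous and nondecreasing in the weights. By the choice of $W$, (\ref{eq-toroidal}) therefore holds for every toroidal $E$. The same reasoning applies to the reductions over $\KK$, where we now work.

Let $\mathcal E$ be the finite set of toroidal divisors with $\ord_EB<1/t$. Choose over $\kappa^*$ a smooth projective model $W'\to W$ which contains them, and a very ample divisor $Q'$ on it. Apply Proposition~\ref{adjunction} with a fixed $\lambda$. If a divisor $\bar E\subset F^\nu$ lies over $E\in\mathcal E$, then $F^\nu$ and $W'_\KK$ are isomorphic near a general point of $\bar E$. The multiplicity in Proposition~\ref{adjunction}(2) is then at most the $Q'$-degree of the corresponding divisor on $W'_\KK$. By (\ref{eq-degree}) this is at most a fixed multiple of $1/\lambda$. Taking $\lambda$ large, we obtain for almost all $i$ an effective $\Xi$ such that
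\[
K_{F^\nu}+\Xi\sim_\QQ\tau P,\qquad\tau\leq t,
\]
and such that every $\bar E$ lying over some $E\in\mathcal E$ has coefficient at least $\theta(E)-t$ in $\Xi$.

Consider on $F^\nu$ the divisor
\[
G_\omega=\dv(h^{\ell t}\omega)+\ell\,\Xi+\ell t(1+c_1)D_{s_0}.
\]
Let $\bar E\subset F^\nu$ be any prime divisor and $\xi$ its coefficient in $\Xi$. By (\ref{eq-order}), its coefficient in $G_\omega$ is at least
\[
\ord_{\bar E}D+\ell(A_{Z,B}(\bar E)-1)+\ell t\ord_{\bar E}B+\ell\xi.
\]
This is nonnegative if $\bar E$ is not toroidal, or if $\ord_{\bar E}B\geq1/t$. In the remaining case $\bar E$ lies over some $E\in\mathcal E$. By (\ref{eq-toroidal}) the expression is then at least $\ell(-\theta(E)+t+\xi)\geq0$.

Thus $G_\omega$ is effective. It is $\QQ$-linearly equivalent to $\ell(\tau+t(1+c_1)a/m)P$. For any other section $\omega'$, the polar divisor of $\omega'/\omega$ on $W_\KK$ is at most $(G_\omega)_W$. For general $\omega$ and $\omega'$, this polar divisor is a member of the moving part. By (\ref{eq-degree}) its $Q$-degree is at most $C_1\ell t$, with $C_1$ independent of $t$, $\ell$ and $i$. For almost all $i$ the moving part has the same degree as over $\kappa^*$. This proves the claim.

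\textbf{Step 4: Conclusion.} Work over the algebraically closed field $\KK^*\supset\kappa^*$. Suppose that $K_W+\Gamma$ is pseudoeffective. Then $K_W+\Gamma+tH$ is big, so its positive part is the limit of the moving parts in the claim, divided by $\ell$. Since $H$ is nef, $N_\sigma(K_W+\Gamma+tH)\leq N_\sigma(K_W+\Gamma)$. Therefore
\[
P_\sigma(K_W+\Gamma)\cdot Q^{d-1}\leq P_\sigma(K_W+\Gamma+tH)\cdot Q^{d-1}\leq C_1t
\]
for all rational $t>0$. As $P_\sigma(K_W+\Gamma)$ is pseudoeffective, it is numerically trivial.

So Theorem~\ref{char-zero} applies in every case. Its conclusion passes to the reductions for almost all $i$. But a big divisor has positive intersection with a product of $d-1$ big and nef divisors. This contradicts (\ref{eq-big}), and Theorem~\ref{positivity} is proved.
\end{proof}

\section{The automorphism scheme of a stable pair.}\label{sec-end}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
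Let $p_0,a_0,\varepsilon_0$ be as in Theorem~\ref{positivity}. Put $v_0=\varepsilon_0^n$, $a'=(n+1)a_0+1$ and
\[
C=\max\big\{p_0,\ 1/v_0,\ 3^na'((a_0a')^n+n)\big\}.
\]
Let $(X_j,\Delta_j)$ be the components of the normalization of $(X,\Delta)$, with the conductor included in the boundary. They are normal stable pairs with coefficients in $\Phi_N$, and their volumes add up to $v$. By Theorem~\ref{positivity} their number is at most $v/v_0<p$.

No $\Aut(X_j,\Delta_j)$ contains a subgroup scheme of order $p$. For $\alpha_p$ and $\ZZ/p$ this is Proposition~\ref{unipotent}. For $\mu_p$, Proposition~\ref{quotient} would give a normal stable pair of volume at most $v/p<v_0$.

Suppose that the Lie algebra of $\Aut(X,\Delta)$ is nonzero. Then it contains a vector field $D\neq0$ with $D^p=0$ or $D^p=D$~\cite{RS76}. Since $p\neq2$, at a singular point of codimension one $X$ is \'etale locally a union of two smooth branches meeting transversally. A derivation of a reduced ring preserves its minimal primes. Hence $D$ preserves both branches and their intersection. So $D$ lifts to the normalization and is tangent to the conductor, first in codimension one and then everywhere by normality. On some $X_j$ it gives a subgroup scheme $\alpha_p$ or $\mu_p$ of $\Aut(X_j,\Delta_j)$, which is impossible. Thus $\Aut(X,\Delta)$ is \'etale. Its points preserve an ample class, so it is of finite type and therefore finite.

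An automorphism of order $p$ would map each of the fewer than $p$ components $X_j$ to itself, and would act nontrivially on one of them. This is also impossible. Hence the order of $\Aut(X,\Delta)$ is prime to $p$.

Finally, if $X$ is irreducible, the whole group acts faithfully on its normalization. Proposition~\ref{quotient} and Theorem~\ref{positivity} give $|\Aut(X,\Delta)|\leq v/v_0\leq Cv$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{moduli}}]
By Theorem~\ref{main}, $\operatorname{Hom}(\Omega_X,\OO_X)=0$. This implies (1) by~\cite[Corollary 2.6.4]{Se06}. In (2) all stabilizers are reduced, so the diagonal of $\mathcal M$ is unramified and $\mathcal M$ is Deligne-Mumford. Their orders are prime to $p$, so $\mathcal M$ is tame.
\end{proof}

\end{document}
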